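\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16cm,top=2cm,bottom=2cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{ass}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\db}{\overline\partial}
\newcommand{\Dir}{\mathsf D}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\title{Toeplitz operators on harmonic forms\\ for line bundles of arbitrary curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
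Let $L$ be a Hermitian holomorphic line bundle over a projective manifold. We develop Berezin--Toeplitz quantization on the harmonic $(0,q)$ forms with values in $L^k$, for every $q$, with no assumption on the curvature and no spectral gap. We prove an optimal off-diagonal estimate for the Bergman kernel and a zero--one law. The law says that the normalized Bergman density is, up to an optimal error $O(k^{-1/2})$ in $L^1_{\rm loc}$, the characteristic function of a set whose perimeter is locally bounded uniformly in $k$. We deduce a Szeg\H{o} limit theorem, and we show that the star product expansion holds to all orders modulo operators of small rank.
\end{abstract}
\tableofcontents

\section{Introduction}

Let $(L,h^L)$ be a Hermitian holomorphic line bundle over a compact connected complex manifold $M$ of dimension $n\geq1$. The circle bundle of $L^*$ is a CR manifold. The Fourier components of its Szeg\H{o} projector on $(0,q)$ forms are the Bergman projections onto the harmonic forms with values in $L^k$. When the curvature is positive and $q=0$, the associated Toeplitz operators quantize $M$, by the work of Boutet de Monvel--Guillemin \cite{BG} and Bordemann--Meinrenken--Schlichenmaier \cite{BMS}. Galasso and Hsiao \cite{GH} obtained a star product when the curvature is everywhere non-degenerate with $q$ negative eigenvalues; see also \cite{MM}.

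If the curvature changes signature, the Kodaira Laplacian can have about $k^n$ non-zero eigenvalues of size $O(k^{-\infty})$. Microlocal methods do not distinguish their eigenforms from harmonic forms, and the known results for $0<q<n$ avoid this difficulty. Berman \cite{Be2} assumes that the curvature has no points of index $q\pm1$. Hsiao and Marinescu \cite{HM1,HM2} either replace harmonic forms by lower energy forms or assume a small spectral gap; see also \cite{Ch}. Much more is known for $q=0$. There Berman \cite{Be3} proved that the sections of a big line bundle fill the contact set of the plurisubharmonic envelope, and Finski \cite{F1,F2} proved that Toeplitz operators form an algebra and obey a Szeg\H{o} theorem, even for Bernstein--Markov measures. For $0<q<n$ and a general metric, the only asymptotic result on the Bergman kernel that we know is the upper bound \eqref{e-morse} below. In this work we treat all degrees and all smooth metrics.

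We turn to the statements; the notation is completed in Section~\ref{s-prelim}. Our only hypothesis is the following.

\begin{ass}
$M$ is projective and $h^L$ is smooth.
\end{ass}

Fix $q\in\{0,\ldots,n\}$ and any Hermitian metric on $M$, with volume form $dv$ and distance $d$. Let $\Box^q_k$ be the Kodaira Laplacian on $\Omega^{0,q}(M,L^k)$ and let $B_k$ be the orthogonal projection onto $\Ker\Box^q_k$. The Toeplitz operator with symbol $f$ is
\[T_{f,k}:=B_k\circ f\circ B_k:\Ker\Box^q_k\to\Ker\Box^q_k.\]
Let $M(q)$ be the open set where the curvature $R^L$ is non-degenerate with $q$ negative eigenvalues. Define $\rho\geq0$ on $M$ and $\beta_k$ on $M(q)$ by
\[\rho\,dv:=\frac1{n!}\Big|\Big(\frac{i}{2\pi}R^L\Big)^n\Big|,\qquad \beta_k(x):=\frac{\tr B_k(x,x)}{k^n\rho(x)}.\]
Berman's local form \cite{Be1} of Demailly's Morse inequalities \cite{De} states that
\begin{equation}\label{e-morse}
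k^{-n}\tr B_k(x,x)\leq C,\qquad \limsup_{k\to\infty}k^{-n}\tr B_k(x,x)\leq 1_{M(q)}(x)\rho(x).
\end{equation}

Our first result says that harmonic forms are always localized.

\begin{thm}\label{t-1}
There is $C>0$ such that, for all $k\geq1$,
\[\int_{M\times M}|B_k(x,y)|^2\,d(x,y)^2\,dv(x)\,dv(y)\leq Ck^{n-1}.\]
For all Lipschitz functions $f,g$ on $M$ we have, in trace norm,
\[\norm{T_{f,k}T_{g,k}-T_{fg,k}}_1\leq C\operatorname{Lip}(f)\operatorname{Lip}(g)\,k^{n-1}.\]
\end{thm}

The main result is a zero--one law. Outside a thin set, the Morse bound \eqref{e-morse} is either attained or the density vanishes.

\begin{thm}\label{t-2}
There are open sets $D_k\subset M(q)$ such that, for every open $U\Subset M(q)$ and all $k\geq1$,
\[\int_U|\beta_k-1_{D_k}|\,dv\leq\frac{C_U}{\sqrt k},\qquad \int_U|d\beta_k|\,dv\leq C_U,\qquad \operatorname{Per}(D_k;U)\leq C_U,\]
where $\operatorname{Per}(D_k;U)$ is the perimeter of $D_k$ in $U$. Moreover,
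\begin{equation}\label{e-global}
\lim_{k\to\infty}\int_M\big|k^{-n}\tr B_k(x,x)-1_{D_k}(x)\rho(x)\big|\,dv(x)=0.
\end{equation}
\end{thm}

\begin{cor}\label{c-1}
For all continuous $f:M\to\mathbb R$ and $\Phi:\mathbb R\to\mathbb R$,
\[k^{-n}\Tr\Phi(T_{f,k})=\int_{D_k}\Phi(f)\,\rho\,dv+o(1).\]
Every sequence of integers $k\to\infty$ has a subsequence along which $1_{D_k}\to1_D$ in $L^1(M)$, where $D\subset M(q)$ has locally finite perimeter in $M(q)$. Thus every weak limit of the measures $k^{-n}\tr B_k(x,x)\,dv$ has the form $1_D\,\rho\,dv$.
\end{cor}

In degree zero we get a regularity statement for a pluripotential free boundary.

\begin{cor}\label{c-2}
Let $L$ be big, let $\phi$ be the weight of $h^L$, and let $\phi_e$ be the upper envelope of the plurisubharmonic weights $\leq\phi$. Then $\{\phi_e=\phi\}$ has locally finite perimeter in $M(0)$.
\end{cor}

Our last result is the counterpart of \cite[Theorem 1.3]{GH} for arbitrary curvature. Let $\{\cdot,\cdot\}$ be the Poisson bracket defined by the curvature on $M(q)$, normalized as in \cite{GH}.

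\begin{thm}\label{t-3}
There are bidifferential operators $C_j$ on $M(q)$, defining an associative star product with
\[C_0(f,g)=fg,\qquad C_1(f,g)-C_1(g,f)=i\{f,g\},\]
such that the following holds. For all $f,g\in\mathcal C^\infty_c(M(q))$ and $N\geq0$ there are operators $F_k$ on $\Ker\Box^q_k$ of rank $O(k^{n-1/10})$ with
\[\Big\Vert T_{f,k}T_{g,k}-\sum_{j=0}^Nk^{-j}T_{C_j(f,g),k}-F_k\Big\Vert=O(k^{-N-1})\]
in operator norm.
\end{thm}

The orders $k^{n-1}$ and $k^{-1/2}$ are optimal, and $F_k$ cannot be omitted (Remark~\ref{r-sharp}). The exponent $1/10$ has not been optimized. For $0<q<n$ we do not prove that the whole sequence $D_k$ converges. That would imply the existence of $\lim k^{-n}\dim H^q(M,L^k)$, a question raised in \cite{Ku}.

The proofs never estimate the small eigenvalues. They use only that holomorphic operators preserve closed forms and exact forms. For multiplication by sections of an ample bundle, this fact and a comparison of heat traces give Theorem~\ref{t-1} (Section~\ref{s-global}); the argument is in the spirit of the Berger--Shaw inequality \cite{BSh}. At the scale $k^{-1/2}$, meromorphic differential operators of order one provide all creation and annihilation operators. These act irreducibly on the Fock space, which is the reason for the zero--one law. Sections~\ref{s-local} and~\ref{s-01} make this quantitative, using Tuynman's identity \cite{Tu} and Stein's equation for the Gaussian \cite{St}. Section~\ref{s-star} upgrades the law to all orders by an estimate of Agmon type \cite{Ag}, with the theorem of \cite{GH} as the local model.

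\section{Preliminaries}\label{s-prelim}

\subsection{Standard notations}

We write $(\cdot|\cdot)$ and $\norm\cdot$ for $L^2$ products and norms. For operators, $\norm\cdot$, $\norm\cdot_1$ and $\norm\cdot_2$ are the operator, trace and Hilbert--Schmidt norms. Functions and sections are identified with multiplication operators. We put $d_x:=d(x,\cdot)$ and $\langle t\rangle:=1+|t|$. Constants $C,c>0$ never depend on $k$ or on the point $x$. A local weight $\phi$ of $L$ is given by $|e|^2=e^{-\phi}$ for a holomorphic frame $e$, so $R^L=\partial\db\phi$.

Let $F$ be a Hermitian holomorphic line bundle. On $F$-valued forms put $\Dir:=\db+\db^*$ and $\Box:=\Dir^2$. Let $E\subset Z\subset L^2_{(0,q)}(M,F)$ be the closed subspaces of $\db$-exact and $\db$-closed forms, and let $P_W$ be the orthogonal projection onto a closed subspace $W$. By Hodge theory the harmonic projection is $P_Z-P_E$. For $W\in\{E,Z,E^\perp,Z^\perp\}$, the operator $P_W$ preserves smoothness and commutes with $\Box$, so
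\begin{equation}\label{e-energy}
\norm{\Dir P_Wu}\leq\norm{\Dir u}.
\end{equation}
We shall use the standard heat trace bound \cite[Section 1.6]{MM}
\begin{equation}\label{e-weyl}
\Tr e^{-\Box^q_k/2k}\leq Ck^n,\qquad q=0,\ldots,n.
\end{equation}

\subsection{An auxiliary ample bundle}

Fix a very ample line bundle $A$ such that $H^1(M,A)=0$ and $T^{1,0}M\otimes A$ is globally generated. Fix a basis $(s_j)$ of $H^0(M,A)$, and give $A$ the metric for which $\sum|s_j|^2=1$. Let $\bar s_j$ be the adjoint of $s_j$, a smooth section of $A^{-1}$. For the Chern connection we have $\sum\bar s_j\nabla s_j=\partial\sum|s_j|^2$. Hence
\begin{equation}\label{e-fs}
\sum\bar s_js_j=1,\qquad\sum\bar s_j\nabla s_j=0,\qquad\sum s_j\nabla\bar s_j=0.
\end{equation}
The functions $f_{ij}:=\bar s_is_j$ embed $M$ smoothly, so
\begin{equation}\label{e-embed}
d(x,y)^2\leq C\sum_{i,j}|f_{ij}(x)-f_{ij}(y)|^2.
\end{equation}

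On $F$-valued forms, let $\nabla$ be the product of the Chern connection of $F$ and a fixed Hermitian connection on the bundles $T^{*0,q}M$. In a local frame $\Dir=\sum_a\mathsf c(e^a)\nabla_{e_a}+\mathsf c_0$, where the Clifford multiplication $\mathsf c$ and the endomorphism $\mathsf c_0$ do not depend on $F$. Therefore
\begin{equation}\label{e-leibniz}
\Dir(su)=s\Dir u+\mathsf c(\nabla s)u
\end{equation}
when $s$ is a smooth function or a smooth section of $A^{\pm1}$.

\begin{lem}\label{l-tuyn}
Let $v$ be a smooth complex vector field on $M$, possibly with values in $A$. For smooth forms $u,w$,
\[|(\nabla_vu|w)|\leq C(\norm u+\norm{\Dir u})(\norm w+\norm{\Dir w}),\]
with $C$ independent of $F$.
\end{lem}

\begin{proof}
By the Clifford relations there is a one form $\eta$, a constant multiple of the metric dual of $v$, such that $\nabla_v-\Dir\mathsf c(\eta)-\mathsf c(\eta)\Dir$ is a bundle map independent of $F$. Now use that $\Dir$ is formally self-adjoint.
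\end{proof}

\subsection{The non-degenerate case}

We recall the known results that serve as a local model. For (a) and (b) see \cite{BS,HM1}, \cite[Sections 1.5 and 8.2]{MM} and, in CR form, \cite[Section 3.1]{GH}. Part (c) is \cite[Theorem 1.3]{GH}; see also \cite{HM2}.

\begin{thm}\label{t-model}
Let $Y$ be a compact Hermitian manifold of dimension $n$ with a Hermitian holomorphic line bundle $L$ such that $Y(q)=Y$. Let $\Pi=\Pi_k$ be the projection onto the harmonic $(0,q)$ forms with values in $L^k$. For large $k$ the following hold.

{\rm(a)} $\norm{(1-\Pi)u}\leq Ck^{-1/2}\norm{\Dir u}$ for all $u\in\Omega^{0,q}(Y,L^k)$.

{\rm(b)} Modulo terms that are $O(k^{-\infty})$ with all derivatives, $\Pi(y,x)$ vanishes away from the diagonal, and equals $k^n\sigma(y,x)^ka(y,x,k)$ near any point of the diagonal. Here $a(\cdot,\cdot,k)$ is bounded in $\mathcal C^\infty$ and $\tr a(x,x,k)=\rho(x)+O(k^{-1})$. The smooth section $\sigma$ of $L\boxtimes L^*$ satisfies $\sigma=1$ and $\nabla\sigma=0$ on the diagonal. In real coordinates,
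\[\log|\sigma(y,x)|^2=-\tfrac12(y-x)\cdot H(x)(y-x)+O(|y-x|^3),\]
where $H(x)$ is symmetric positive definite and $(2\pi)^{-n}\sqrt{\det H}\,dx=\rho\,dv$.

{\rm(c)} For smooth $f,g$, $\norm{\Pi f\Pi g\Pi-\sum_{j\leq N}k^{-j}\Pi C_j(f,g)\Pi}=O(k^{-N-1})$. The $C_j$ are bidifferential operators that depend only on the germs of the two metrics. They define an associative star product, with $C_0(f,g)=fg$ and $C_1(f,g)-C_1(g,f)=i\{f,g\}$.
\end{thm}

\section{Toeplitz operators on harmonic forms}\label{s-global}

\subsection{Closed and exact forms}

For use in Section~\ref{s-star} we allow a weight. Let $\psi\in\mathcal C^\infty(M,\mathbb R)$ satisfy
\[1+\sup|d\psi|\leq\Lambda\leq\sqrt k.\]
Multiplication by $e^\psi$ is an isometry from the $L^2$ space of the metric $e^{2\psi}h^{L^k}$ to the usual one. It carries the exact and closed forms to $e^\psi E$ and $e^\psi Z$. It carries the operator $\db+\db^*$ of the weighted metric to an operator $\Dir_\psi$ with $\norm{\Dir_\psi-\Dir}\leq C\Lambda$. Put $\Box_\psi:=\Dir_\psi^2$. Since $\Box_\psi\geq\frac12\Box-Ck$, the min-max principle and \eqref{e-weyl} give $\Tr e^{-\Box_\psi/k}\leq Ck^n$.

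A prime will denote the corresponding object for $L^k\otimes A$. Let $V$ be $e^\psi E$ or $e^\psi Z$, and put $P:=P_V$, $P':=P_{V'}$. As $s_j$ is holomorphic, $s_jV\subset V'$. Hence
\[\Delta_j:=P's_j-s_jP=P's_j(1-P).\]

\begin{thm}\label{t-hs}
With $C$ independent of $\psi$ and $\Lambda$,
\[\sum_j\norm{e^{-\Box'_\psi/2k}\Delta_j}_2^2+\sum_j\norm{\Delta_je^{-\Box_\psi/2k}}_2^2\leq Ck^{n-1}.\]
\end{thm}

\begin{proof}
We work with the weighted metric and drop $\psi$ from the notation. For a $\Box$-invariant subspace $W$ put $\Theta(W):=\Tr(e^{-\Box/k}|_W)$. Let $\Theta_q$ be this trace on all $(0,q)$ forms.

Choose an orthonormal basis $(u_a)$ of eigenforms of $\Box/k$ in degree $q$, with eigenvalues $\lambda_a$, such that each $u_a$ lies in $V$ or in $V^\perp$. We write $a\in V$ or $a\notin V$ accordingly. Choose $(u'_b)$ and $\lambda'_b$ in the same way, and put
\[p_{ab}:=\sum_j|(s_ju_a|u'_b)|^2.\]
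By \eqref{e-fs}, all row and column sums of $(p_{ab})$ equal $1$. Moreover,
\begin{equation}\label{e-tri}
p_{ab}=0\quad\text{if }a\in V,\ b\notin V'.
\end{equation}
When we expand $\sum_j\norm{\Dir(s_ju)}^2$ by \eqref{e-leibniz}, the cross terms cancel by \eqref{e-fs}. The sum is therefore at most $\norm{\Dir u}^2+C_*\norm u^2$ for a constant $C_*$, and the same holds with $\bar s_j$ in place of $s_j$. This means that
\[\sum_bp_{ab}\lambda'_b\leq\lambda_a+\frac{C_*}k,\qquad\sum_ap_{ab}\lambda_a\leq\lambda'_b+\frac{C_*}k.\]
By Jensen's inequality,
\[r_a:=\sum_bp_{ab}e^{-\lambda'_b}-e^{-\lambda_a-C_*/k}\geq0,\qquad r'_b:=\sum_ap_{ab}e^{-\lambda_a}-e^{-\lambda'_b-C_*/k}\geq0.\]
We have $\sum r_a=\Theta'_q-e^{-C_*/k}\Theta_q$, $\sum r'_b=\Theta_q-e^{-C_*/k}\Theta'_q$ and $\Theta_q\leq Ck^n$. It follows that, in every degree,
\begin{equation}\label{e-jensen}
|\Theta'_q-\Theta_q|+\sum_ar_a+\sum_br'_b\leq Ck^{n-1}.
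\end{equation}

Let $M'$ be a smooth divisor of $A$. The cohomology of $(L^k\otimes A)|_{M'}$ has dimension $O(k^{n-1})$. By the restriction sequence,
\[\dim H^q(M,L^k\otimes A)-\dim H^q(M,L^k)=O(k^{n-1})\quad\text{for all }q.\]
Indicating degrees by superscripts, Hodge theory gives
\[\Theta(E^0)=0,\qquad\Theta(Z^q)=\Theta(E^q)+\dim H^q,\qquad\Theta(E^{q+1})=\Theta_q-\Theta(Z^q).\]
By induction on $q$, both $\Theta(V')-\Theta(V)$ and $\Theta(V'^\perp)-\Theta(V^\perp)$ are $O(k^{n-1})$.

Now sum the definition of $r_a$ over $a\notin V$. By \eqref{e-tri}, the terms with $b\notin V'$ add up to $\Theta(V'^\perp)$. Hence
\[\sum_{a\notin V,\,b\in V'}p_{ab}e^{-\lambda'_b}\leq\Theta(V^\perp)-\Theta(V'^\perp)+\sum_ar_a\leq Ck^{n-1}.\]
Next sum the definition of $r'_b$ over $b\in V'$. The terms with $a\in V$ add up to $\Theta(V)$. Hence
\[\sum_{a\notin V,\,b\in V'}p_{ab}e^{-\lambda_a}\leq\Theta(V')-\Theta(V)+\sum_br'_b\leq Ck^{n-1}.\]
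The two left sides are the two sums in the statement.
\end{proof}

\begin{cor}\label{c-hs}
Let $J$ be an operator of rank $O(k^n)$ with values in $\Omega^{0,q}(M,L^k)$, such that $\norm J+\norm{\Dir J}\leq C$. Then
\[\norm{\Delta_jJ}_2^2+\norm{[P,f_{ij}]J}_2^2\leq C\Lambda^2k^{n-1}.\]
\end{cor}

\begin{proof}
Split $J=1_{[0,k]}(\Box_\psi)J+1_{(k,\infty)}(\Box_\psi)J$. Theorem~\ref{t-hs} bounds $\Delta_j$ on the first term. The square of the Hilbert--Schmidt norm of the second term is at most $k^{-1}\norm{\Dir_\psi J}_2^2\leq C\Lambda^2k^{n-1}$. The same argument on $L^k\otimes A$ bounds $\Delta_i^*s_jJ$. Finally,
\begin{equation}\label{e-comm}
[P,f_{ij}]=\bar s_i\Delta_j-\Delta_i^*s_j.\qedhere
\end{equation}
\end{proof}

\subsection{Proof of Theorem~\ref{t-1}}

Take $\psi=0$ and write $B=B_k$. The operator $\delta_j:=B's_j-s_jB$ is the difference of the operators $\Delta_j$ for $Z$ and for $E$. Also $(1-B')\delta_j(1-B)=0$. So Theorem~\ref{t-hs} gives
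\[\norm{\delta_j}_2\leq\norm{B'\delta_j}_2+\norm{\delta_jB}_2\leq Ck^{(n-1)/2}.\]
As in \eqref{e-comm}, $[B,f_{ij}]=\bar s_i\delta_j-\delta_i^*s_j$. The kernel of this commutator is $B(x,y)(f_{ij}(y)-f_{ij}(x))$, so the first assertion follows from \eqref{e-embed}. It implies $\norm{[B,f]}^2_2\leq C\operatorname{Lip}(f)^2k^{n-1}$. The second assertion then follows from
\[T_{f,k}T_{g,k}-T_{fg,k}=B[B,f][B,g]B.\tag*{$\square$}\]

\section{Preliminaries on local models}\label{s-local}

From now on $k$ is large. Let $p\in M(q)$. Choose holomorphic coordinates at $p$ and a frame of $L$ such that $\phi=\phi_0+O(|z|^3)$, where $\phi_0=\pi\sum\pm|z_j|^2$. The torus $Y=\mathbb C^n/\mathbb Z[i]^n$ carries a Hermitian line bundle of constant curvature with weight $\phi_0$ near $0$. Add to this weight the product of $\phi-\phi_0$ with a cut-off function at a small fixed scale. The change is small in $\mathcal C^2$, so $Y(q)=Y$. Extend also the Hermitian metric of $M$ from a neighborhood of $p$ to $Y$.

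A small ball $\Omega$ centered at $p$ is now a subset of both $M$ and $Y$, and all data agree near $\overline\Omega$. We extend the real coordinates $y_1,\ldots,y_{2n}$ from a neighborhood of $\overline\Omega$ to smooth functions on $M$ and on $Y$. Fix an open cube $U$ with $p\in U\Subset\Omega$, and $\chi\in\mathcal C^\infty_c(\Omega,[0,1])$ equal to $1$ near $\overline U$. Let $\Pi$ be as in Theorem~\ref{t-model} and put
\[J:=\chi\Pi:L^2_{(0,q)}(Y,L^k)\to L^2_{(0,q)}(M,L^k).\]
Since $\Dir J=\mathsf c(d\chi)\Pi$, Corollary~\ref{c-hs} applies to $J$.

By Theorem~\ref{t-model}(b), for every $N$,
\begin{align}
|\Pi(y,z)|&\leq C_Nk^n\langle\sqrt k\,d(y,z)\rangle^{-N},\label{e-k0}\\
\nabla_{j}\Pi(y,z)&=-k\sum_m\gamma_{jm}(y)(y_m-z_m)\Pi(y,z)+O\big(k^n\langle\sqrt k\,d(y,z)\rangle^{-N}\big).\label{e-k1}
\end{align}
In \eqref{e-k1}, $y\in\Omega$ and $\nabla_j$ is the covariant derivative along $\partial/\partial y_j$. The smooth matrix $\gamma$ comes from the linear part of $\sigma^{-1}\nabla_j\sigma$, so $2\re\gamma=H$. For $x\in U$ put
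\[\ell_{j,x}(y):=\sum_m\gamma_{jm}(x)(y_m-x_m).\]
For $u$ in the range of $\Pi$, let $u^\sharp(y):=k^n\int_Y\langle\sqrt k\,d(y,z)\rangle^{-2n-1}|u(z)|\,dv(z)$. Then
\begin{equation}\label{e-sharp}
|u|\leq Cu^\sharp,\qquad\norm{u^\sharp}\leq C\norm u,\qquad\sup u^\sharp\leq Ck^{n/2}\norm u.
\end{equation}
Differentiating $u=\Pi u$ by \eqref{e-k1} and replacing $\gamma(y)$ by $\gamma(x)$, we get on $\Omega$
\begin{equation}\label{e-grad}
\nabla_ju=-k\ell_{j,x}u+k\Pi(\ell_{j,x}u)+O\big(\langle\sqrt k\,d_x\rangle u^\sharp\big).
\end{equation}

\begin{lem}\label{l-repr}
For $u\in\Ker\Box^q_k$ on $M$, $u-\Pi\chi u=O(k^{-\infty})\norm u$ in $\mathcal C^1(\overline U)$.
\end{lem}

\begin{proof}
Put $w:=(1-\Pi)\chi u$ on $Y$. Then $\Pi w=0$, and $\Dir w=0$ in the interior of $\{\chi=1\}$. Let $\chi_1,\chi_2$ be cut-off functions supported there, with $\chi_2=1$ near $\operatorname{supp}\chi_1$. Theorem~\ref{t-model}(a) gives $\norm{(1-\Pi)\chi_1w}\leq Ck^{-1/2}\norm{\chi_2w}$. By \eqref{e-k0}, $\Pi\chi_1w=[\Pi,\chi_1]w$ satisfies the same bound up to $O(k^{-\infty})\norm u$. Iterating with nested cut-off functions, we get $w=O(k^{-\infty})\norm u$ in $L^2$ near $\overline U$. Interior elliptic estimates for $\Dir w=0$ lose only a power of $k$.
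\end{proof}

\begin{defn}
A measurable family $(w_x)_{x\in U}$ in the range of $\Pi$, depending on $k$, is \emph{admissible} if
\[\norm{w_x}\leq C,\qquad\norm{d_xw_x}\leq Ck^{-1/2},\qquad k^n\int_U|(u|w_x)|^2dv(x)\leq C\norm u^2\quad\text{for all }u.\]
\end{defn}

By Schur's test, a family in the range of $\Pi$ is admissible as soon as
\begin{equation}\label{e-peak}
|w_x|\leq C_Nk^{n/2}\langle\sqrt k\,d_x\rangle^{-N}\quad\text{for all }N.
\end{equation}
Let $(\xi_\alpha)$ be an orthonormal frame of $T^{*0,q}M\otimes L^k$ on $\Omega$. The coherent states
\[e^\alpha_x:=k^{-n/2}\Pi(\cdot,x)\xi_\alpha(x)\]
are admissible by \eqref{e-k0}. They satisfy $(u|e^\alpha_x)=k^{-n/2}\langle\Pi u(x)|\xi_\alpha(x)\rangle$.

\begin{lem}\label{l-loc}
Let $\Lambda$, $P$, $\Delta_j$ be as in Section~\ref{s-global} and let $(w_x)$ be admissible. Then
\[\int_U\Big(\norm{\Delta_j\chi w_x}^2+\norm{d_xP\chi w_x}^2+\norm{d_x(1-P)\chi w_x}^2\Big)dv(x)\leq\frac{C\Lambda^2}k.\]
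\end{lem}

\begin{proof}
Expanding in an orthonormal basis, we see that $k^n\int_U\norm{Sw_x}^2dv(x)\leq C\norm S_2^2$ for every Hilbert--Schmidt operator $S$. Apply this to the two operators of Corollary~\ref{c-hs}. By \eqref{e-embed},
\[\norm{d_xP\chi w_x}\leq C\sum_{i,j}\norm{(f_{ij}-f_{ij}(x))P\chi w_x}\leq C\sum_{i,j}\norm{[P,f_{ij}]\chi w_x}+C\norm{d_x\chi w_x}.\]
This bounds the second term, and the third follows by the triangle inequality.
\end{proof}

\section{Proofs of Theorem~\ref{t-2}, Corollary~\ref{c-1} and Corollary~\ref{c-2}}\label{s-01}

In this section $\psi=0$, $\Lambda=1$, $V\in\{E,Z\}$ and $P=P_V$.

\subsection{The commutator estimate}

The trivial bound for the integrand in the next lemma is $k^{-1/2}$. Theorem~\ref{t-2} rests on the gain of a second factor $k^{-1/2}$.

\begin{lem}\label{l-key}
Let $f\in\mathcal C^\infty(M)$ and let $(e_x)$, $(w_x)$ be admissible. Then
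\[\int_U\big|([P,f]\chi e_x\,|\,\chi w_x)\big|\,dv(x)\leq\frac Ck.\]
\end{lem}

\begin{proof}
Let $\mathcal G$ be the finite dimensional space of pairs $(v,\tau)$, where $v\in H^0(M,T^{1,0}M\otimes A)$ and $\tau$ is a smooth section of $A$ such that $\tau-v(\phi)$ is holomorphic for every local weight $\phi$. The forms $\db(v(\phi))=\sum v^j\phi_{j\bar m}d\bar z_m$ glue to a $\db$-closed $A$-valued form. Since $H^1(M,A)=0$, every $v$ occurs in such a pair.

Let $x\in M(q)$. Since $R^L(x)$ is non-degenerate and $v(x)$ is arbitrary, $\db\tau(x)$ is arbitrary. We can add to $\tau$ any holomorphic section, and $A$ is very ample. Hence \emph{every $1$-jet at $x$ of a smooth section of $A$ is the jet of some $\tau$ with $(v,\tau)\in\mathcal G$.}

For $(v,\tau)\in\mathcal G$ define, in holomorphic coordinates and frames,
\[\mathcal D\Big(\sum u_Id\bar z_I\Big):=\sum\big(v(u_I)+k(\tau-v(\phi))u_I\big)d\bar z_I.\]
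This is a globally defined operator from $L^k$-valued forms to $L^k\otimes A$-valued forms. Indeed, $v-kv(\phi)$ is the Chern derivative, and the transition matrices of the $d\bar z_I$ are antiholomorphic. The operator $\mathcal D$ commutes with $\db$, so it maps smooth elements of $V$ into $V'$. It differs from $\nabla_v+k\tau$ by a bundle map independent of $k$. Lemma~\ref{l-tuyn} therefore gives, for smooth $u\in V$ and $w'\in V'^\perp$,
\begin{equation}\label{e-triang}
|(\tau u|w')|\leq\frac Ck(\norm u+\norm{\Dir u})(\norm{w'}+\norm{\Dir w'}),
\end{equation}
uniformly on bounded subsets of $\mathcal G$.

Now let $x\in U$. Choose $s\in H^0(M,A)$ with $|s(x)|=1$, and then $(v,\tau)\in\mathcal G$ with $\tau=(f-f(x))s+O(d_x^2)$. Since $\overline U$ is compact in $M(q)$, we can take these in bounded sets independent of $x$. Then
\[\tau=O(d_x),\qquad f-f(x)=\bar s\tau+O(d_x^2)\quad\text{on }M.\]
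Put $u:=P\chi e_x$, $w:=(1-P)\chi w_x$ and $w':=(1-P')s\chi w_x$. Then $(u|w)=0$ and $sw=w'+(P's-sP)\chi w_x$. By \eqref{e-energy}, the norms on the right of \eqref{e-triang} are bounded. Thus
\begin{align*}
|(fu|w)|&\leq|(\tau u|sw)|+C\norm{d_xu}\,\norm{d_xw}\\
&\leq\frac Ck+C\norm{d_xu}\Big(\sum_j\norm{\Delta_j\chi w_x}+\norm{d_xw}\Big).
\end{align*}
By Lemma~\ref{l-loc}, the integral of this over $U$ is $O(k^{-1})$. This bounds the contribution of the last term in $[P,f]=Pf(1-P)-(1-P)fP$. For the other term, exchange the two families and replace $f$ by $\bar f$.
\end{proof}

Put
\[G:=J^*PJ=\Pi\chi P\chi\Pi,\qquad u^\alpha_x:=Ge^\alpha_x=k^{-n/2}G(\cdot,x)\xi_\alpha(x).\]

\begin{lem}\label{l-ann}
For every admissible family $(w_x)$,
\[\int_U|(\ell_{j,x}u^\alpha_x|w_x)|\,dv(x)\leq\frac Ck.\]
\end{lem}

\begin{proof}
We drop the indices $\alpha$ and $x$. We have
\[(\ell_ju|w)=(\ell_j\chi e|P\chi w)-([P,\ell_j]\chi e|\chi w)-((1-\Pi)\chi P\chi e|\bar\ell_jw).\]
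By Theorem~\ref{t-model}(a) and \eqref{e-energy},
\begin{equation}\label{e-gapuse}
\norm{(1-\Pi)\chi P\chi e}\leq Ck^{-1/2}.
\end{equation}
Since $\norm{\bar\ell_jw}\leq Ck^{-1/2}$, the third term is $O(k^{-1})$. The commutator $[P,\ell_j]$ is a combination of the $[P,y_m]$ with bounded coefficients, so Lemma~\ref{l-key} applies to the second term. By \eqref{e-k1}, $\ell_j\chi e=-k^{-1}\nabla_j(\chi e)+O(k^{-1})$ in $L^2$. So the first term is $O(k^{-1})$, by Lemma~\ref{l-tuyn} and \eqref{e-energy}.
\end{proof}

\subsection{The zero--one law for closed and exact forms}

For a closed subspace $W\subset L^2_{(0,q)}(M,L^k)$ and $x\in U$, put
\[b_W(x):=k^{-n}\tr(J^*P_WJ)(x,x)=\sum_\alpha\norm{P_W\chi e^\alpha_x}^2,\qquad\beta_W:=b_W/\rho.\]
By Theorem~\ref{t-model}(b),
\begin{equation}\label{e-upper}
\beta_W\geq0,\qquad\beta_W+\beta_{W^\perp}\leq1+C/k.
\end{equation}

\begin{thm}\label{t-01}
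For $V\in\{E,Z\}$,
\[\int_U|d\beta_V|\,dv\leq C,\qquad\int_U\dist(\beta_V,\{0,1\})\,dv\leq Ck^{-1/2}.\]
\end{thm}

\begin{proof}
Write $b=b_V$. Since $G$ is self-adjoint,
\[\partial_jb(x)=2k^{-n/2}\sum_\alpha\re\langle(\nabla_ju^\alpha_x)(x)|\xi_\alpha(x)\rangle.\]
By \eqref{e-grad} at the point $x$ and \eqref{e-sharp}, this equals $2k\sum_\alpha\re(\ell_{j,x}u^\alpha_x|e^\alpha_x)+O(1)$. The first estimate now follows from Lemma~\ref{l-ann}. We prove the second in three steps.

\emph{Step 1: an integral identity.} On $\mathbb R^{2n}$ consider the vector field
\[\Xi(\zeta):=\frac{\zeta}{|\zeta|^{2n}}\,e^{|\zeta|^2/2}\int_{|\zeta|}^\infty t^{2n-1}e^{-t^2/2}dt.\]
It satisfies $\operatorname{div}(e^{-|\zeta|^2/2}\Xi)=(2\pi)^n\delta_0-e^{-|\zeta|^2/2}$. Hence, for $\varphi\in\mathcal C^\infty_c(\mathbb R^{2n})$,
\[\int\Xi\cdot(\nabla\varphi+\zeta\varphi)\,d\zeta=\int\varphi\,d\zeta-(2\pi)^n\varphi(0).\]
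The field $\Xi$ is $\zeta$ times a polynomial of degree $n$ in $|\zeta|^{-2}$ without constant term. So $\Xi=\Xi^0+\Xi^1$, where $\Xi^0$ is integrable with compact support and $\Xi^1$ is a smooth symbol of order $-1$.

For $x\in U$ let $m_{j,x}(y)$ be the $j$-th component of $H(x)^{-1/2}\,\Xi\big(\sqrt k\,H(x)^{1/2}(y-x)\big)$, and split $m_{j,x}=m^0_{j,x}+m^1_{j,x}$ accordingly. A change of variables gives
\[k^{-1/2}\sum_j\int m_{j,x}\big(\partial_j\varphi+2k(\re\ell_{j,x})\varphi\big)dy=\int\varphi\,dy-\frac{(2\pi)^n\varphi(x)}{k^n\sqrt{\det H(x)}}.\]
Fix $\alpha$ and write $u_x=u^\alpha_x$. Choose $\varphi$ so that $\varphi\,dy=\chi|u_x|^2dv$, and differentiate $|u_x|^2$ by \eqref{e-grad}. We obtain
\begin{equation}\label{e-stein}
\int\chi|u_x|^2dv-\frac{|u_x(x)|^2}{k^n\rho(x)}=2\sqrt k\sum_j\re(\ell_{j,x}u_x|w_{j,x})+O(k^{-1/2}),
\end{equation}
where $w_{j,x}:=\Pi(\chi m_{j,x}u_x)$. Indeed, the remainder is at most
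\[Ck^{-1/2}\sum_j\int_\Omega|m_{j,x}|\langle\sqrt k\,d_x\rangle(u_x^\sharp)^2dv.\]
These integrals are bounded by \eqref{e-sharp}. This is because $|m^1_{j,x}|\leq C\langle\sqrt k\,d_x\rangle^{-1}$, while $m^0_{j,x}$ has $L^1$ norm $O(k^{-n})$ and is supported in $\{d_x\leq Ck^{-1/2}\}$.

\emph{Step 2: the families $(w_{j,x})$ are admissible.} Since $|u_x|\leq Ck^{n/2}$, the family $\Pi(\chi m^0_{j,x}u_x)$ satisfies \eqref{e-peak}. For $\Pi(\chi m^1_{j,x}u_x)$, the first two conditions follow from the bound on $m^1_{j,x}$ and from the inequality
\[\norm{d_x\Pi w}\leq C\norm{d_xw}+Ck^{-1/2}\norm w,\]
which is a consequence of \eqref{e-k0}.

For the third condition, Fourier inversion for symbols of order $-1$ gives
\[m^1_{j,x}(y)=\int_{\mathbb R^{2n}}\hat m(x,\eta)e^{i\sqrt k\,\eta\cdot(y-x)}d\eta,\qquad|\hat m(x,\eta)|\leq\mu(\eta):=C|\eta|^{1-2n}\langle\eta\rangle^{-2},\]
and $\mu$ is integrable. For any $u\in L^2$ we thus have
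\[|(u|\Pi(\chi m^1_{j,x}u_x))|\leq\int\mu(\eta)\,\big|\big(G(\chi e^{-i\sqrt k\,\eta\cdot y}\Pi u)\,\big|\,e^\alpha_x\big)\big|\,d\eta.\]
The third condition follows from Minkowski's inequality, $\norm G\leq1$ and the admissibility of $(e^\alpha_x)$.

\emph{Step 3: conclusion.} By Lemma~\ref{l-ann}, the left side of \eqref{e-stein} is $O(k^{-1/2})$ in $L^1(U)$. By \eqref{e-gapuse} and Lemma~\ref{l-loc},
\[\sum_\alpha\int\chi|u^\alpha_x|^2dv=\sum_\alpha\int\chi^3|P\chi e^\alpha_x|^2dv+O(k^{-1/2})=b(x)+O(k^{-1/2})\quad\text{in }L^1(U).\]
Since $G(x,x)\geq0$, we also have $\sum_\alpha|u^\alpha_x(x)|^2=k^{-n}\tr(G(x,x)^2)\leq k^nb(x)^2$. So the positive part of $b-b^2/\rho=\rho\beta_V(1-\beta_V)$ is $O(k^{-1/2})$ in $L^1(U)$. Together with \eqref{e-upper}, this proves the second estimate.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{t-2}]
We have $B_k=P_Z-P_E$ and $\dim\Ker\Box^q_k=O(k^n)$. Lemma~\ref{l-repr}, applied to an orthonormal basis of $\Ker\Box^q_k$, gives
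\[\beta_k=\beta_Z-\beta_E+O(k^{-\infty})\quad\text{in }\mathcal C^1(\overline U).\]
Since $\beta_k\geq0$, its distance to $\{0,1\}$ equals its distance to $\{-1,0,1\}$. So Theorem~\ref{t-01} holds for $\beta_k$ on the cube $U$. By a finite covering, it holds on every open $U\Subset M(q)$. Enlarging the constants takes care of the finitely many small $k$.

Let $U_m\Subset M(q)$ be an increasing exhaustion by open sets, and choose $K_m>0$ with $\int_{U_m}|d\beta_k|\,dv\leq K_m$ for all $k$. By the coarea formula there is $t_k\in[\frac13,\frac23]$ such that $D_k:=\{\beta_k>t_k\}$ satisfies
\[\sum_{m\geq1}2^{-m}K_m^{-1}\operatorname{Per}(D_k;U_m)\leq3.\]
Since $|\beta_k-1_{D_k}|\leq2\dist(\beta_k,\{0,1\})$, the three local estimates follow.

By \eqref{e-morse}, the integrand in \eqref{e-global} is uniformly bounded and tends to $0$ pointwise outside $M(q)$. It tends to $0$ in $L^1(U_m)$ for every $m$. This gives \eqref{e-global}.
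\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-1}]
By uniform approximation we may assume that $f$ is smooth and $\Phi(t)=t^m$. Theorem~\ref{t-1} gives $\Tr T_{f,k}^m=\int_Mf^m\tr B_k(x,x)\,dv+O(k^{n-1})$, and we apply \eqref{e-global}. The other assertions follow from the compactness theorem for sets of locally bounded perimeter \cite[Section 3.3]{AFP}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-2}]
For $q=0$, Berman \cite{Be3} proved that $\beta_k\to1_{\{\phi_e=\phi\}}$ almost everywhere on $M(0)$. Now use Theorem~\ref{t-2} and the lower semicontinuity of the total variation.
\end{proof}

\section{Proof of Theorem~\ref{t-3}}\label{s-star}

We keep the notation of Section~\ref{s-local}, and put
\[r:=k^{-1/10},\qquad\varepsilon:=r^2.\]
For sequences of operators, we write $R_k\approx R'_k$ if $R_k-R'_k$ is the sum of an operator of norm $O(k^{-\infty})$ and an operator of rank $O(rk^n)$. Equivalently, $R_k-R_k'$ has norm $O(k^{-\infty})$ on a closed subspace of codimension $O(rk^n)$. This relation is compatible with sums, adjoints and products of uniformly bounded sequences. We write $S^t$ for the $t$-neighborhood of a set $S$ in the coordinates $y$.

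\begin{lem}\label{l-agmon}
Let $W$ be one of $E$, $Z$, $E^\perp$, $Z^\perp$, $L^2_{(0,q)}(M,L^k)$. Let $S$ be a measurable set, depending on $k$, such that $S^{2\varepsilon}\subset U$ and $\int_{S^{2\varepsilon}}\beta_W\,dv=O(r)$. Then there is a closed subspace $W_0\subset W$ of codimension $O(rk^n)$ such that every smooth $u\in W_0$ satisfies
\[\norm{1_Su}\leq O(k^{-\infty})\norm u+C\norm{\Dir u}.\]
\end{lem}

\begin{proof}
Put $\kappa:=(\log k)^2$. Choose smooth functions $0\leq\psi\leq\kappa$ and $0\leq\theta\leq1$ with
\[\psi=\kappa\text{ on }S,\qquad\operatorname{supp}\psi\subset S^\varepsilon,\qquad\theta=1\text{ on }S^\varepsilon,\qquad\operatorname{supp}\theta\subset S^{2\varepsilon},\]
and $1+|d\psi|+|d\theta|\leq\Lambda:=C\kappa/\varepsilon$. For large $k$ we have $\Lambda^4/k\leq r$.

For $0\leq t\leq1$ let $Q_t$ be the orthogonal projection onto $e^{t\psi}W$. Then
\[\frac{d}{dt}Q_t=(1-Q_t)\psi Q_t+Q_t\psi(1-Q_t)=(1-2Q_t)[\psi,Q_t].\]
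Since $e^{t\psi}V^\perp=(e^{-t\psi}V)^\perp$, Lemma~\ref{l-loc} applies to $Q_t$ or to $1-Q_t$, unless $Q_t=1$. Moreover,
\[\norm{[\psi,Q_t]\chi e^\alpha_x}\leq C\Lambda\big(\norm{d_x\chi e^\alpha_x}+\norm{d_xQ_t\chi e^\alpha_x}\big).\]
It follows that
\[\norm{(Q_1-Q_0)J\theta}_2^2=k^n\sum_\alpha\int_U\theta(x)^2\norm{(Q_1-Q_0)\chi e^\alpha_x}^2dv(x)\leq C\Lambda^4k^{n-1}.\]
By hypothesis $\norm{Q_0J\theta}_2^2=k^n\int\theta^2b_W\,dv=O(rk^n)$. Also $\theta\Pi=J\theta+\chi[\theta,\Pi]$, and $\norm{[\theta,\Pi]}_2^2\leq C\Lambda^2k^{n-1}$ by \eqref{e-k0}. Therefore
\[\norm{\Pi\theta Q_1}_2^2=\norm{Q_1\theta\Pi}_2^2=O(rk^n).\]
So $\Pi\theta Q_1$ has $O(rk^n)$ singular values larger than $\frac14$. This gives a closed subspace $W_0\subset W$ of codimension $O(rk^n)$ such that $\norm{\Pi\theta w}\leq\frac14\norm w$ whenever $w=e^\psi u$ with $u\in W_0$.

For such $u$, if smooth, Theorem~\ref{t-model}(a) gives
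\[\norm{(1-\Pi)\theta w}\leq Ck^{-1/2}\big(\Lambda\norm w+e^\kappa\norm{\Dir u}\big)\leq\tfrac14\norm w+e^\kappa\norm{\Dir u}\]
for large $k$. Since $(1-\theta)w=(1-\theta)u$, we get $\norm w\leq\norm u+\frac12\norm w+e^\kappa\norm{\Dir u}$. Finally,
\[\norm{1_Su}\leq e^{-\kappa}\norm w\leq2e^{-\kappa}\norm u+2\norm{\Dir u}.\qedhere\]
\end{proof}

\begin{thm}\label{t-structure}
There are measurable sets $S=S_k\subset U$ such that $1_S\Pi\approx\Pi1_S$ and
\[\theta B_k\approx\theta1_S\Pi\chi\qquad\text{for every }\theta\in\mathcal C^\infty_c(U).\]
\end{thm}

\begin{proof}
Divide $U$ into congruent cubes of side between $r$ and $2r$. For $V\in\{E,Z\}$, let $\nu_V$ be $1$ on the cubes where the mean of $\beta_V$ exceeds $\frac12$, and $0$ on the others. The Poincar\'e inequality on each cube and Theorem~\ref{t-01} give
\begin{equation}\label{e-cubes}
\int_U|\beta_V-\nu_V|\,dv\leq Cr\int_U|d\beta_V|\,dv+C\int_U\dist(\beta_V,\{0,1\})\,dv=O(r).
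\end{equation}
The \emph{core} of a cube is the set of its points at distance more than $4\varepsilon$ from its boundary. Let $S$ be the union of the cores on which $\nu_E=0$ and $\nu_Z=1$. Call a measurable set $N$ \emph{thin} if $N^{2\varepsilon}\subset U$ and $N^{2\varepsilon}$ has volume $O(r)$. By \eqref{e-k0}, $\norm{\Dir J1_U}=O(k^{-\infty})$, and $\Pi(y,z)=O(k^{-\infty})$ when $d(y,z)\geq c\varepsilon$.

\emph{Thin sets.} Let $N$ be thin. Apply Lemma~\ref{l-agmon} with $W=L^2_{(0,q)}(M,L^k)$, first to harmonic forms and then to the forms $J1_Nw$. We get $1_NB_k\approx0$ and $1_N\Pi1_N\approx0$. Since $\norm{\Pi1_Nw}^2=(1_N\Pi1_Nw|w)$, also $\Pi1_N\approx0$. The set $S^\varepsilon\setminus S$ is thin, so
\[1_S\Pi(1-1_S)\approx1_S\Pi1_{S^\varepsilon\setminus S}\approx0.\]
This and its adjoint give $1_S\Pi\approx\Pi1_S$.

\emph{Empty cubes.} Harmonic forms lie in $Z$ and in $E^\perp$. By \eqref{e-cubes} and \eqref{e-upper}, Lemma~\ref{l-agmon} applies with $W=Z$ to the union of the cores where $\nu_Z=0$. It applies with $W=E^\perp$ to the union of the cores where $\nu_E=1$. The part of $\operatorname{supp}\theta$ outside all cores is thin. Hence
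\begin{equation}\label{e-empty}
\theta B_k\approx\theta1_SB_k.
\end{equation}

\emph{Full cubes.} Let $W$ be $E$ or $Z^\perp$. By \eqref{e-cubes} and \eqref{e-upper}, Lemma~\ref{l-agmon} applies to $W$ and the set $S^\varepsilon$. For $u=P_WJ1_Sw$ we have $\norm{\Dir u}=O(k^{-\infty})\norm w$ by \eqref{e-energy}, and
\[\norm u^2=(u|J1_Sw)\leq\norm{1_{S^\varepsilon}u}\,\norm w+O(k^{-\infty})\norm w^2.\]
So $\norm u=O(k^{-\infty})\norm w$ whenever $u\in W_0$, which is a condition of codimension $O(rk^n)$ on $w$. Thus $P_WJ1_S\approx0$. Since $1-B_k=P_E+P_{Z^\perp}$, we get $1_SJ^*B_k\approx1_SJ^*$. By Lemma~\ref{l-repr}, $1_SB_k\approx1_SJ^*B_k$. Together with \eqref{e-empty}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-3}]
The operators $C_j$ of Theorem~\ref{t-model}(c) depend only on germs. Those of the local models therefore glue to an associative star product on $M(q)$. By a partition of unity we may assume that $f\in\mathcal C^\infty_c(U)$, with $U$ as above.

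Let $\theta\in\mathcal C^\infty_c(U)$ equal $1$ near $\operatorname{supp}f$. Theorem~\ref{t-structure} and \eqref{e-k0} give $fB_k(1-\theta)\approx0$. So we may replace $g$ by $\theta g$, and assume that $g\in\mathcal C^\infty_c(U)$ as well. Extend the Toeplitz operators by zero to $L^2$. Theorem~\ref{t-structure} and its adjoint then give
\[T_{f,k}T_{g,k}\approx\chi1_S(\Pi f\Pi g\Pi)1_S\chi,\qquad T_{C_j(f,g),k}\approx\chi1_S(\Pi C_j(f,g)\Pi)1_S\chi.\]
Now apply Theorem~\ref{t-model}(c), and compose with $B_k$ on both sides.
\end{proof}

\begin{rem}\label{r-sharp}
By Theorem~\ref{t-model}(b), the order $k^{n-1}$ in Theorem~\ref{t-1} is attained when the curvature is non-degenerate.

For the other claims, give $\mathcal O(1)\to\mathbb P^1$ a rotation invariant metric whose curvature is negative on one annulus and positive outside its closure. Use an invariant volume form, and take $q=0$. As a function of $\log|z|$, the weight has one double tangent. The contact set is the complement of the corresponding annulus, whose two boundary circles lie in $M(0)$.

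Near such a circle, both $D_k$ and its complement have volume bounded below. Also $|d\beta_k|\leq C\sqrt k$ there, by \eqref{e-k1} and Lemma~\ref{l-repr}. The isoperimetric inequality and the coarea formula then show that $\{\frac13<\beta_k<\frac23\}$ has volume at least $ck^{-1/2}$. So the rate in Theorem~\ref{t-2} is optimal.

Next let $f=\theta(|z|)z/|z|$, where $\theta$ is a cut-off function around the inner circle. In the basis of normalized monomials, $T_{f,k}$ is a weighted shift. By Laplace's method, the mass of $z^m$ passes from the inner circle to the outer one within a bounded number of steps in $m$. Over these steps the weights of the shift drop from nearly $1$ to nearly $0$. Hence $\norm{[T_{f,k},T_{\bar f,k}]}$ does not tend to $0$, and $F_k$ is needed in Theorem~\ref{t-3}.

Exterior products with positive and negative bundles on $\mathbb P^1$ give the same conclusions for all $0\leq q<n$.
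\end{rem}

\end{document}
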